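\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,dsfont,mathtools}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Dx}{|\nabla|}
\newcommand{\one}{\mathds{1}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\diag}{diag}

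\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}

\begin{document}

\title[On Half-Wave Maps of Infinite Energy]{On Half-Wave Maps of Infinite Energy:\\ Global Well-Posedness, Weak Closure,\\ and Hydrodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Cauchy problem for the half-wave maps equation
$$
\pt_t \uu + \uu \wedge \Dx \uu = 0
$$
with arbitrary measurable data $\uu_0 : \R \to \Ss^2$. Below the energy space, limits of smooth solutions are known to leave the sphere. We show that the equation has an exact kinetic formulation, a Vlasov-type equation for a $2\times 2$ matrix-valued distribution of velocities, and that this formulation is globally well-posed on an explicit compact phase space. Its solutions are precisely the limits of rational solutions. Thus we classify all weak limits of finite-energy solutions, without any bound on their energy.

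For measurable data, we give a necessary and sufficient spectral condition for the solution to stay on $\Ss^2$. It holds globally for generic data, whereas for piecewise H\"older data it fails exactly in explicit fans issuing from the jumps. Finally, we prove the hydrodynamic limit for all locally stationary ergodic data and for all times, including those after wave breaking.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the {\bf half-wave maps equation}
\be \tag{H-WM} \label{eq:hwm}
\pt_t \uu + \uu \wedge \Dx \uu = 0, \qquad \uu : \R \times \R \to \Ss^2,
\ee
in the regime where the scale-invariant energy $E[\uu] = \frac12 \int_\R \uu \cdot \Dx \uu \, dx$ is infinite, or tends to infinity along a sequence of solutions. We have two goals. The first is a global well-posedness theory that uses no regularity and no decay of the data. The second is to find the closed equation obeyed by the weak limits of arbitrarily oscillating solutions.

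Let us recall what is known. Lenzmann and Schikorra \cite{LS} classified the traveling solitary waves of finite energy; see also Zhou and Stone \cite{ZS}. Up to rotations, their profiles are
\be \label{eq:soliton}
\mathbf{Q}_v = \big( \sqrt{1-v^2} \, \Re B, \ \sqrt{1-v^2} \, \Im B, \ v \big), \qquad |v| < 1,
\ee
with a finite Blaschke product $B$. They observed that $B = e^{\im x}$ gives waves of infinite energy, and they asked about complete integrability and turbulent behavior. G\'erard and Lenzmann found a Lax pair \cite{GL18} and an explicit formula, with which they solved \eqref{eq:hwm} globally for rational data \cite{GL24}. Recently they extended the flow continuously to the energy space, on the circle \cite{GL26a} and on the line \cite{GL26b}. They also proved soliton resolution for data in $\mathbf{p} + H^{1/2}(\R)$ with $\mathbf{p} \in \Ss^2$. Tang and Tian \cite{TT} obtained global well-posedness in the latter class as well, and they showed that the exponent $\frac12$ is optimal: for a step function with antipodal values, the approximating rational solutions converge weakly to a function that is not sphere-valued at any time $t \neq 0$.

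Hence there is no continuous sphere-valued flow on rough data. We will show that there is nevertheless a continuous, deterministic and reversible flow, once we record at each point a {\em distribution of velocities} $v \in [-1,1]$. The map $\uu$ is the first moment of this distribution, and the defect $1 - |\uu|^2$ is carried by the velocities $|v| < 1$ of the waves \eqref{eq:soliton}. The enlarged phase space is cut out by one determinant identity, and every point in it is a limit of rational maps.

It may help to compare with other integrable equations. For the cubic Szeg\H{o} equation, G\'erard and Pushnitski \cite{GP} extended the flow to the whole Hardy space in $L^2$, and no new unknown is needed there. Weak limits of oscillating solutions have been computed in zero-dispersion problems, starting with Lax and Levermore \cite{LL} for KdV; see \cite{MX,Ga,Ge} for the Benjamin--Ono equation. In those problems the oscillations are generated from a fixed profile. For data that oscillate randomly from the start, one expects a kinetic equation for a soliton gas \cite{El}, or generalized hydrodynamics. Rigorous derivations are available for hard rods \cite{BDS}, the box-ball system \cite{CS}, and the Toda lattice \cite{AN}. For quantum relatives of \eqref{eq:hwm}, kinetic descriptions appear in the physics papers \cite{Bu,BE}. Our result for \eqref{eq:hwm} applies to every sequence of data after extraction of a subsequence. For locally stationary random data, the whole family converges under the sole assumption of ergodicity.

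\section{Kinetic Formulation and Global Well-Posedness} \label{sec:main}

We identify a vector $\uu \in \R^3$ with the traceless Hermitian matrix
$$
U = \begin{bmatrix} u_3 & u_1 + \im u_2 \\ u_1 - \im u_2 & -u_3 \end{bmatrix},
$$
so that \eqref{eq:hwm} reads $\pt_t U = -\frac{\im}{2} [U, \Dx U]$. Let $\PP$ be the set of Borel measures $\mu$ on $[-1,1]$ with values in the nonnegative $2 \times 2$ matrices and total mass $\one$. It is compact and metrizable in the weak-$*$ topology. We introduce the Cauchy transform and a closed subset of $\PP$ by
\be \label{def:G}
m_\mu(\lambda) = \int_{[-1,1]} \frac{\mu(dv)}{\lambda - v}, \qquad
\GG = \Big\{ \mu \in \PP : \det m_\mu(\lambda) \equiv \frac{1}{\lambda^2 - 1} \Big\}.
\ee
Let $\mu \in \GG$ and $U = \int v \, d\mu$. Expanding the determinant at $\lambda = \infty$ gives $\tr U = 0$ and $\det U + \tr \int v^2 d\mu = 1$. Thus $U$ corresponds to a vector $\uu \in \R^3$ with
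\be \label{eq:defect}
1 - |\uu|^2 = \int (1 - v^2) \, \tr \mu(dv).
\ee
In particular $|\uu| \leq 1$. Equality holds exactly when $\mu = \frac12 (\one + U) \delta_1 + \frac12 (\one - U) \delta_{-1}$, that is, when $m_\mu(\lambda) = (\lambda - U)^{-1}$. We call such measures {\bf pure} and use them to regard $\Ss^2$ as a subset of $\GG$.

A {\bf state} is a measurable map $\nu : \R \to \GG$, $x \mapsto \nu_x$, defined up to null sets. The set of all states is our phase space $\KK$. It contains the set $L^\infty(\R; \Ss^2)$ of all measurable maps into the sphere. For a state $\nu$, we write $m(x,\lambda)$ for the Cauchy transform of $\nu_x$, and $U(x)$ or $\uu(x)$ for its first moment.

As in the study of solitary waves in \cite{LS}, we pass to the upper half-plane, but now by a nonlinear extension. For $\lambda > 1$, the matrix $m(\cdot, \lambda)$ is bounded and uniformly positive. By the Wiener--Masani theorem \cite{WM}, every such function factors as
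\be \label{eq:WM}
m(x,\lambda) = \Phi_\lambda(x) \Phi_\lambda(x)^* \quad \mbox{a.\,e.}, \qquad \Phi_\lambda, \ \Phi_\lambda^{-1} \in H^\infty(\C_+; \C^{2 \times 2}),
\ee
uniquely up to a constant unitary factor on the right of $\Phi_\lambda$. We show in Lemma \ref{lem:ext} that, for each $z = x + \im y \in \C_+$, there is a unique $\nu^e_z \in \GG$ whose Cauchy transform is
$$
m^e(z,\lambda) = \Phi_\lambda(z) \Phi_\lambda(z)^* \quad \mbox{for $\lambda > 1$}.
$$
The first moment of $\nu^e_z$ is the usual harmonic extension $U^e(z)$. We say that $\nu_n \to \nu$ {\bf in} $\KK$ if $\nu^e_{n,z} \to \nu^e_z$ for every $z \in \C_+$. This implies $\uu_n \rightharpoonup \uu$ weakly-$*$ in $L^\infty$, and on $L^\infty(\R; \Ss^2)$ it is the same as convergence in $L^2_\loc$; see Lemma \ref{lem:top}.

A {\bf kinetic solution} on an interval $I$ is a continuous curve $\nu : I \to \KK$ that satisfies
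\be \tag{K} \label{eq:K}
\pt_t \nu^e + v \, \pt_x \nu^e = (\pt_z U^e) \, \nu^e + \nu^e \, (\pt_z U^e)^*, \qquad U^e = \int v \, \nu^e(dv),
\ee
as distributions in $(t,z,v) \in I \times \C_+ \times \R$. Here $\pt_z = \frac12 (\pt_x - \im \pt_y)$. The products make sense because $U^e$ is harmonic.

Let $\Pi$ be the projection of $L^2(\R; \C^2)$ onto positive frequencies, and let $T_A = \Pi A \Pi$ be the Toeplitz operator with symbol $A$. We regard the Szeg\H{o} kernel $k_z(x) = \frac{\im}{2\pi} (x - \bar z)^{-1}$ as a linear map from $\C^2$ to $L^2(\R; \C^2)$.

\begin{thm}[Global Well-Posedness] \label{thm:gwp}
The space $\KK$ is compact and metrizable, and the following holds.
\begin{itemize}
\item[(i)] {\bf Existence and Uniqueness:} For every $\nu_0 \in \KK$, there is a kinetic solution $\nu(t) = S_t \nu_0$ on $\R$ with $\nu(0) = \nu_0$. It is unique on every interval containing $0$.
\item[(ii)] {\bf Continuity:} The map $(t, \nu_0) \mapsto S_t \nu_0$ is continuous on $\R \times \KK$, and $S_{t+s} = S_t S_s$.
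\item[(iii)] {\bf Consistency:} Every solution $\uu \in C(I; \mathbf{p} + H^2(\R))$ of \eqref{eq:hwm}, where $\mathbf{p} \in \Ss^2$, is a kinetic solution.
\item[(iv)] {\bf Explicit Formula:} If the datum is $\uu_0 \in L^\infty(\R; \Ss^2)$ and $T = T_{U_0}$, then
$$
\int g \, d\nu^e_{t,z} = 4 \pi y \, k_{t,z}^* \, g(T) \, k_{t,z} \quad \mbox{with} \quad k_{t,z} = k_z - t (X + tT - \bar z)^{-1} T k_z
$$
for all $g \in C([-1,1])$. Here $X$ is multiplication by $x$ on $L^2(\R; \C^2)$.
\end{itemize}
\end{thm}

The next theorem shows that \eqref{eq:K} is the completion of \eqref{eq:hwm}. It uses the following result of G\'erard and Lenzmann \cite[Theorem 1.2]{GL24}, whose sign convention differs from ours by time reversal: {\em for every rational $\uu_0 : \R \to \Ss^2$, equation \eqref{eq:hwm} has a unique solution $\uu \in C(\R; \uu_0(\infty) + H^\infty(\R))$ with datum $\uu_0$.} We call these the rational solutions. Our proofs use no other result on \eqref{eq:hwm}.

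\begin{thm}[Complete Classification of Weak Limits] \label{thm:closure}
The rational maps $\R \to \Ss^2$ are dense in $\KK$. Consequently:
\begin{itemize}
\item[(i)] Every sequence of rational solutions has a subsequence that converges in $\KK$, locally uniformly in time, to a kinetic solution.
\item[(ii)] Every kinetic solution is such a limit.
\end{itemize}
In particular, the weak-$*$ limits of rational solutions are exactly the first moments of kinetic solutions.
\end{thm}

\begin{remarks*}
1) The energy-space flow of \cite[Theorem 1.2]{GL26b} is the continuous extension of the rational flow. By Theorem \ref{thm:gwp}, it is a restriction of $S_t$. So Theorem \ref{thm:closure} also describes all limits of the solutions constructed there.

2) For the profile \eqref{eq:soliton}, the operator $T_U$ equals $v$ on the first-component functions in $L^2_+ \ominus B L^2_+$, and its square is the identity on their orthogonal complement in $L^2_+$. Hence the part of $\nu^e_z$ in $(-1,1)$ is $(1 - |B(z)|^2) \diag(1,0) \, \delta_v$. One may think of $\nu^e_{x + \im y}$ as the distribution of soliton velocities seen from the point $x$ at resolution $y$. Note that \eqref{eq:K} holds for each single solution, with no scaling limit involved.

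3) Uniqueness is asserted among kinetic solutions, and not among all distributional solutions of \eqref{eq:hwm}. We do not address the propagation of higher Sobolev regularity.
\end{remarks*}

\subsection{Comments on the Proofs}
Uniqueness is proved by integrating the Cauchy transform of \eqref{eq:K} along complex characteristics. Two solutions with the same datum then differ by a factor that is holomorphic in $\lambda$ near $[-1,1]$, and a Liouville argument shows that this factor is trivial. The idea is familiar from Riemann--Hilbert methods, as in Ward's construction \cite{Wa}.

For existence, we use the operator $X + tT$. Its restriction to the Hardy space is the adjoint of the operator in the explicit formula of \cite{GL24}. The stability principle of \cite{GL26a,GL26b} is used there to show that an associated map is unitary for data of finite energy. For general data this fails. We treat $X + tT$ as a self-adjoint operator in the manner of Lax and Phillips \cite{LP}, and we keep the part of the Hilbert space that the wave operator misses. This part stores the velocity distribution.

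Theorem \ref{thm:closure} is a $G$-closure theorem in the sense of the theory of composites \cite{Mi}. Convergence in $\KK$ is an analogue for Toeplitz operators of the $H$-convergence of Murat and Tartar \cite{MT}; see \cite{Wau} for an abstract nonlocal version. Our construction is inspired by the sequential laminates of Clark and Milton \cite{CM} for planar polycrystals. We write a finitely supported element of $\GG$ as the homogenization of a loop of elements that have one atom less in $(-1,1)$, and we iterate.

\section{Rough Data and the Hydrodynamic Limit} \label{sec:appl}

\subsection{Measurable Data}
For $\uu_0 \in L^\infty(\R; \Ss^2)$, let $\uu(t)$ be the first moment of $S_t \uu_0$. We now ask where $\uu(t)$ lies on the sphere. Define
$$
\WW = \{ \uu_0 \in L^\infty(\R; \Ss^2) : |\uu(t)| = 1 \mbox{ a.\,e., for every } t \in \R \}.
$$
A curve in $L^\infty(\R; \Ss^2)$ that is continuous in $L^2_\loc$ is called a {\bf weak solution} of \eqref{eq:hwm} if
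\be \label{eq:weak}
\frac{d}{dt} \int_\R \varphi \, \uu \, dx = \frac12 \int_\R \uu \wedge \big[ \Dx, \varphi \big] \uu \, dx \quad \mbox{for all $\varphi \in C_c^\infty(\R)$}.
\ee
The commutator is bounded on $L^2$, and its kernel $\frac{\varphi(x) - \varphi(x')}{\pi (x - x')^2}$ is integrable outside a compact square. So the right side is well defined and continuous under bounded convergence in $L^2_\loc$.

\begin{thm}[Spectral Criterion and Generic Data] \label{thm:rough}
Let $\uu_0 \in L^\infty(\R; \Ss^2)$ and $t \in \R$.
\begin{itemize}
\item[(i)] If $\uu_n$ are rational solutions with $\uu_n(0) \to \uu_0$ in $L^2_\loc$, then $\uu_n(t) \rightharpoonup \uu(t)$, and for every bounded measurable $E \subset \R$,
$$
\lim_{n \to \infty} \int_E |\uu_n(t) - \uu(t)|^2 \, dx = \int_E \big( 1 - |\uu(t)|^2 \big) dx .
$$
\item[(ii)] The operator $X + t T_{U_0}$ on $L^2(\R; \C^2)$ is purely absolutely continuous, with spectral multiplicity $N_t(x) \geq 2$. For a.\,e.~$x \in \R$,
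$$
|\uu(t,x)| = 1 \quad \Longleftrightarrow \quad N_t(x) = 2 .
$$
\item[(iii)] In the $L^2_\loc$-topology, $\WW$ is an invariant dense $G_\delta$-subset of $L^\infty(\R; \Ss^2)$. The flow is continuous on $\R \times \WW$, and its trajectories in $\WW$ are weak solutions of \eqref{eq:hwm}.
\end{itemize}
\end{thm}

By (i), $\WW$ is the largest set of data to which the rational flow extends continuously in $L^2_\loc$. For piecewise regular data, we can locate the defect exactly.

\begin{thm}[Fans Issuing from Jumps] \label{thm:jump}
Let $\uu_0 : \R \to \Ss^2$ be continuous outside a locally finite, possibly empty, set $\{x_j\}$. Assume that there are $\uu_j^+ \neq \uu_j^-$ and $\alpha_j > 0$ with $|\uu_0(x_j \pm h) - \uu_j^\pm| = O(h^{\alpha_j})$ as $h \to 0^+$. Set $c_j = \frac12 |\uu_j^+ + \uu_j^-|$. Then, for every $t \neq 0$ and up to a null set,
$$
\{ x : |\uu(t,x)| < 1 \} = \bigcup_j \big\{ x : c_j |t| \leq |x - x_j| \leq |t| \big\}.
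$$
\end{thm}

The example of \cite{TT} has two jumps, both with $c_j = 0$.

\subsection{Oscillating and Random Data}
Let $(\tau_x)_{x \in \R}$ be a measurable, measure-preserving, ergodic flow on a standard probability space $\Omega$. Write $\psi \circ \tau_x = e^{\im x D} \psi$ with a self-adjoint operator $D$ on $L^2(\Omega; \C^2)$. Let $Q = \one_{D \geq 0}$, and let $\mathbb{E} = \one_{D = 0}$ be the projection onto the constants. For any measurable $\FF : \R \times \Omega \to \Ss^2$, with matrix $F$, consider the data
\be \label{eq:osc}
\uu_0^\eps(x) = \FF(x, \tau_{x/\eps} \omega).
\ee
This covers modulated periodic, quasi-periodic and random data. By scaling, the limit $\eps \to 0$ is the Euler-scale limit for the slowly modulated data $\FF(\eps x, \tau_x \omega)$. We define the {\bf cell operator} $\mathsf{T}_x$ on $Q L^2(\Omega; \C^2)$ and a measure $\bar\nu_x \in \PP$ by
\be \label{eq:cell}
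\mathsf{T}_x = Q F(x, \cdot) Q, \qquad \int g \, d\bar\nu_x = \mathbb{E} \, g(\mathsf{T}_x) \, \mathbb{E}.
\ee

\begin{thm}[Hydrodynamic Limit for All Times] \label{thm:hydro}
In the setting above, $\bar\nu \in \KK$. Let $\nu(t) = S_t \bar\nu$.
\begin{itemize}
\item[(i)] As $\eps \to 0$, we have $S_t \uu_0^\eps \to \nu(t)$ in $\KK$, in probability and locally uniformly in $t \in \R$. In particular, $\uu^\eps(t)$ converges weakly-$*$ in probability to the first moment of $\nu(t)$.
\item[(ii)] Suppose that $\Omega = \R / 2\pi\Z$ with the translation flow and that $\FF$ is continuous. Then, for every $t$ and a.\,e.~$x$,
$$
\supp \nu_{t,x} \subset \{ v \in [-1,1] : v \in \sigma(\mathsf{T}_{x - tv}) \}.
$$
\end{itemize}
\end{thm}

If the data \eqref{eq:osc} are continuous in $x$, then $\uu^\eps$ is a sphere-valued weak solution by Theorems \ref{thm:rough} and \ref{thm:jump}. Part (ii) confines the velocities to the branches of the multivalued solution of Burgers' equation $\pt_t v + v \pt_x v = 0$, with the cell spectrum as datum. For modulations of the infinite-energy waves of \cite{LS}, the limit is fully explicit.

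\begin{cor}[Modulated Plane Waves] \label{cor:plane}
Let $v_0 : \R \to [-1,1]$ be measurable and
$$
\uu_0^\eps(x) = \Big( \sqrt{1 - v_0(x)^2} \, \cos \frac{x}{\eps}, \ \sqrt{1 - v_0(x)^2} \, \sin \frac{x}{\eps}, \ v_0(x) \Big).
$$
Then, for every $t \in \R$, as $\eps \to 0^+$,
$$
\uu^\eps(t,x) \rightharpoonup \Big( 0, \ 0, \ -1 + \int_{-1}^1 \one_{\{ v < v_0(x - tv) \}} \, dv \Big).
$$
\end{cor}

\begin{remarks*}
1) If $v_0$ is $C^1$ with $|v_0| < 1$, and if the roots $v_1 < \dots < v_{2n+1}$ of $v = v_0(x - tv)$ are simple, then the third component equals $v_1 - v_2 + \dots + v_{2n+1}$. This is Brenier's transport-collapse formula \cite{Br}, which also governs the zero-dispersion limit of the Benjamin--Ono equation \cite{MX,Ga,Ge}. For $v_0$ with values in $\{\pm 1\}$, we recover the profile computed in \cite{TT}.

2) No finite number of moments of $\nu$ determines the evolution of $\uu$; see the remark after Lemma \ref{lem:diag}.

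3) Theorem \ref{thm:hydro} gives neither a rate of convergence nor the local profile of the oscillations.
\end{remarks*}

\subsection{Comments on the Proofs}
Since $S_t$ is continuous on $\KK$, the hydrodynamic limit reduces to a linear homogenization problem at time zero. Formula \eqref{eq:cell} is the counterpart of the Bergman--Milton spectral representation, in the form given by Golden and Papanicolaou \cite{GoPa}. The inclusion in Theorem \ref{thm:hydro} (ii), and one half of Theorem \ref{thm:jump}, come from the fact that joint approximate eigenvalues of $(X,T)$ move by free transport. To show that the fans are filled, we construct scattering states that concentrate at a jump, using Cook's method \cite{RS}.

\subsection*{Definitions and Notations}
We write $L^2 = L^2(\R; \C^2)$, $L^2_+ = \Pi L^2$ and $L^2_- = (\one - \Pi) L^2$. Scalar products are antilinear in the first entry. Inverses of Toeplitz operators are taken on $L^2_+$. We have $k_z^* f = f(z)$ for $f \in L^2_+$, and
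$$
k_z^* k_w = \kappa(z,w) \one \quad \mbox{with} \quad \kappa(z,w) = \frac{\im}{2\pi (z - \bar w)}, \qquad \kappa(z,z) = \frac{1}{4\pi y}.
$$
By the Herglotz theorem, a matrix function $m$ is the Cauchy transform of an element of $\PP$ if and only if it is holomorphic off $[-1,1]$, satisfies $m(\bar\lambda) = m(\lambda)^*$ and $\Im m \leq 0$ on $\C_+$, and $\lambda m(\lambda) \to \one$ at infinity. Convergence in $\PP$ is equivalent to convergence of $m_\mu(\lambda)$ at all rational $\lambda > 1$.

We also use the Schur complement formula. If $C$ is bounded, positive and invertible, and $P_E$ is the orthogonal projection onto a closed subspace $E$, then
\be \label{eq:schur}
\big( f, (P_E C^{-1} |_E)^{-1} f \big) = \min_{G \perp E} \big( f + G, C (f + G) \big) \quad \mbox{for $f \in E$}.
\ee

\section{Analysis of the Phase Space}

\subsection{Realizations and the Extension to $\C_+$}
For the moment we drop the determinant condition, and we call any measurable map $\nu : \R \to \PP$ a {\bf field}. A {\bf realization} $(\LL, X, V, W)$ consists of a separable Hilbert space $\LL$, a self-adjoint operator $X$, a self-adjoint contraction $V$ commuting with $e^{\im s X}$, and an isometry $W : L^2 \to \LL$ with $W e^{\im s x} = e^{\im s X} W$ for all $s \in \R$.

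For $g \in C([-1,1])$, the operator $W^* g(V) W$ commutes with all $e^{\im s x}$, so it is a multiplication operator. By the Riesz theorem and separability, there is a unique field $\nu$ with
$$
W^* g(V) W = \int g \, d\nu_x \quad \mbox{for all $g \in C([-1,1])$},
$$
and we speak of a realization of $\nu$. Every field has a {\bf canonical realization}: take the space $\LL_\nu = \int^\oplus_\R L^2(\nu_x) \, dx$ of functions $F(x,v) \in \C^2$ with $\iint F^* \nu_x(dv) F \, dx < \infty$, the multiplications by $x$ and $v$, and the inclusion of the functions that do not depend on $v$.

Given a realization, we identify $L^2$ with $W L^2$ and define
\be \label{def:T}
\HH = \LL \ominus L^2_-, \qquad T = P V P, \qquad
m(z,w,\lambda) = \frac{k_z^* (\lambda - T)^{-1} k_w}{\kappa(z,w)},
\ee
where $P$ is the orthogonal projection onto $\HH$. For a sphere-valued map we can take $\LL = L^2$ and $V = U$, and then $T = T_U$. The {\bf kernel} $m(z,w,\lambda)$ is holomorphic in $(z, \bar w, \lambda)$ for $z, w \in \C_+$ and $\lambda \notin [-1,1]$. It satisfies
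\be \label{eq:bound}
|m(z,w,\lambda)| \leq \frac{|z - \bar w|}{2 \sqrt{\Im z \, \Im w} \ \mathrm{dist}(\lambda, [-1,1])}, \qquad \lim_{\lambda \to \infty} \lambda \, m(z,w,\lambda) = \one .
\ee
A function with these holomorphy properties is determined by its values for $z = w$ and $\lambda > 1$. We refer to this fact as {\em polarization}.

\begin{lemma} \label{lem:ext}
Let $\nu$ be a field with any realization, and let $\Phi_\lambda$ be as in \eqref{eq:WM}.
\begin{itemize}
\item[(i)] For $\lambda > 1$, we have
\be \label{eq:kernel}
m(z,w,\lambda) = \frac{k_z^* \, T_{m(\cdot,\lambda)^{-1}}^{-1} \, k_w}{\kappa(z,w)} = \Phi_\lambda(z) \Phi_\lambda(w)^* .
\ee
Thus the kernel depends only on $\nu$, and the extension $\nu^e_z \in \PP$ exists and is given by $\int g \, d\nu^e_z = 4\pi y \, k_z^* g(T) k_z$. Its first moment is $U^e(z)$.
\item[(ii)] For a.\,e.~$x$, we have $\nu^e_{x + \im y} \to \nu_x$ as $y \to 0^+$.
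\item[(iii)] If $\nu \in \KK$, then $\det m(z,w,\lambda) \equiv (\lambda^2 - 1)^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply \eqref{eq:schur} to $\lambda - V$ with $L^2 \subset \LL$, and to $\lambda - T$ with $L^2_+ \subset \HH$. The orthogonal complement is $\LL \ominus L^2$ in both cases, so the two minima agree for $f \in L^2_+$. Hence the compression of $(\lambda - T)^{-1}$ to $L^2_+$ is $T_{m^{-1}}^{-1}$. Since $T_{m^{-1}} = T_{\Phi^{-1}}^* T_{\Phi^{-1}}$, its inverse is $T_\Phi T_\Phi^*$. Now \eqref{eq:kernel} follows from $k_z^* T_\Phi = \Phi(z) k_z^*$. The first moment of $\nu^e_z$ is $4\pi y \, k_z^* U k_z$, which is the Poisson integral of $U$.

Part (ii) is Fatou's theorem for $\Phi_\lambda$ with rational $\lambda > 1$. In (iii), the function $\det \Phi_\lambda$ and its reciprocal are bounded and holomorphic, and they have constant modulus on $\R$. So $\det \Phi_\lambda$ is a constant of modulus $(\lambda^2 - 1)^{-1/2}$. The claim follows for $\lambda > 1$, and then for all $\lambda$ by analytic continuation.
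\end{proof}

\subsection{Compactness}
\begin{lemma} \label{lem:top}
The space $\KK$ has the following properties.
\begin{itemize}
\item[(i)] Convergence in $\KK$ is equivalent to locally uniform convergence of the kernels, and it implies $\uu_n \rightharpoonup \uu$ weakly-$*$.
\item[(ii)] $\KK$ is metrizable and compact.
\item[(iii)] If $\nu_{n,x} \to \nu_x$ for a.\,e.~$x$, then $\nu_n \to \nu$ in $\KK$.
\item[(iv)] On $L^\infty(\R; \Ss^2)$, the topology of $\KK$ is that of $L^2_\loc$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(z_j, \lambda_j)$ enumerate the points of $\C_+ \times (1,\infty)$ with rational coordinates. By \eqref{eq:bound}, Montel's theorem and polarization, convergence of all the values $m_n^e(z_j, \lambda_j)$ to $m^e(z_j, \lambda_j)$ is equivalent to locally uniform convergence of the kernels. Hence it is equivalent to convergence in $\KK$. By Lemma \ref{lem:ext} (ii), these values separate states. So $\KK$ is metrized by
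\be \label{eq:metric}
d(\nu, \tilde\nu) = \sum_j 2^{-j} \min \big\{ 1, |m^e(z_j, \lambda_j) - \tilde m^e(z_j, \lambda_j)| \big\}.
\ee
Pointwise convergence of the Poisson integrals $U_n^e$ gives weak-$*$ convergence of $U_n$.

Given a sequence in $\KK$, we pass to a subsequence such that $\Phi_{n,\lambda} \to \Phi_\lambda$ locally uniformly for all rational $\lambda > 1$. This is possible, and $\Phi_\lambda^{\pm 1} \in H^\infty$, because $|\Phi_{n,\lambda}|^2 \leq (\lambda - 1)^{-1}$ and $|\Phi_{n,\lambda}^{-1}|^2 \leq \lambda + 1$. Then $\nu^e_{n,z}$ converges to some $\mu_z \in \GG$ whose Cauchy transform at these $\lambda$ is $\Phi_\lambda(z) \Phi_\lambda(z)^*$. By Fatou's theorem, $\mu_{x + \im y}$ has a limit $\nu_x \in \GG$ for a.\,e.~$x$, with Cauchy transform $\Phi_\lambda(x) \Phi_\lambda(x)^*$. Thus $\nu \in \KK$ and $\nu^e_z = \mu_z$, which proves compactness.

In (iii), the operators $T_{m_n^{-1}}$ converge strongly and are bounded below by $\lambda - 1$. So their inverses converge strongly, and we conclude by \eqref{eq:kernel}. Part (iv) follows from (i) and (iii), since unit vector fields that converge weakly to a unit vector field converge in $L^2_\loc$.
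\end{proof}

\section{Proving Global Well-Posedness}

\subsection{Complex Characteristics and Uniqueness}
Let $\nu$ be a kinetic solution, and put $a = \pt_z U^e$. This function is continuous in $(t,z)$ and holomorphic in $z$, and $|a| \lesssim 1/y$ because $|U| \leq 1$. Testing \eqref{eq:K} against $(\lambda - v)^{-1}$ gives
\be \label{eq:Km}
\pt_t m^e + \lambda \, \pt_x m^e = a \, m^e + m^e a^* .
\ee
Conversely, \eqref{eq:Km} for all $\lambda > 1$ implies \eqref{eq:K}. We integrate \eqref{eq:Km} in time and polarize. It follows that the kernel $m(t,z,w,\lambda)$ is $C^1$ and solves
\be \label{eq:pol}
\pt_t m + \lambda (\pt_z + \pt_{\bar w}) m = a(t,z) \, m + m \, a(t,w)^* .
\ee
Fix $t$. For $\lambda$ in the strip $|t| |\Im \lambda| < \Im z$, we let $\Psi(z,\lambda) = Y(t)$, where
$$
Y'(s) = a\big( s, z - (t-s) \lambda \big) Y(s), \qquad Y(0) = \one .
$$
The matrix $\Psi$ is invertible and holomorphic in $\lambda$ in the whole strip, including the segment $[-1,1]$. Solving \eqref{eq:pol} along its characteristics, we get
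\be \label{eq:transport}
m(t,z,w,\lambda) = \Psi(z,\lambda) \, m(0, z - t\lambda, w - t\bar\lambda, \lambda) \, \Psi(w, \bar\lambda)^*
\ee
whenever $\lambda \notin [-1,1]$ and $|t| |\Im \lambda| < \min \{ \Im z, \Im w \}$.

\begin{prop} \label{prop:unique}
Two kinetic solutions that agree at time $0$ are equal.
\end{prop}

\begin{proof}
Fix $t$ and $z$. Let $m_1, m_2$ be the two kernels at time $t$, and set $G = \Psi_1 \Psi_2^{-1}$. By \eqref{eq:transport},
\be \label{eq:compare}
m_1(z,w,\lambda) = G(z,\lambda) \, m_2(z,w,\lambda) \, G(w,\bar\lambda)^* .
\ee
Choose a simple closed contour $\Gamma$ around $[-1,1]$ inside the strip belonging to $z$. We take $w = \im \rho$ with $\rho \to +\infty$. The following estimates are uniform in $\lambda \in \Gamma$.

The bound on $a$ gives $G(\im \rho, \bar\lambda) = \one + O(\rho^{-1})$. Next, $\sqrt{\rho} \, k_{\im \rho} \rightharpoonup 0$ and $|\kappa(z, \im\rho)|^{-1} = O(\rho)$, while $(\bar\lambda - T)^{-1} k_z$ ranges over a compact set. So \eqref{def:T} gives $m_2 = o(\rho^{1/2})$. By Lemma \ref{lem:ext} (iii) and Cramer's rule for $2 \times 2$ matrices, also $m_2^{-1} = o(\rho^{1/2})$. Thus \eqref{eq:compare} yields
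$$
m_1 m_2^{-1} = G(z,\lambda) \big( \one + m_2 \, O(\rho^{-1}) \, m_2^{-1} \big) \to G(z,\lambda).
$$
The left side is holomorphic in $\lambda \notin [-1,1]$ and equals $\one$ at infinity. For $\lambda_0 \in [-1,1]$, Cauchy's formula therefore shows that
$$
G(z,\lambda_0) = \lim_{\rho \to \infty} \frac{1}{2\pi \im} \oint_\Gamma \frac{(m_1 m_2^{-1})(z, \im\rho, \lambda)}{\lambda - \lambda_0} \, d\lambda = \one .
$$
Hence $G \equiv \one$, and $m_1 = m_2$ by \eqref{eq:compare} and analytic continuation.
\end{proof}

\subsection{Existence}
Let $\nu_0 \in \KK$ with any realization, and let $\HH$, $P$, $T$ be as in \eqref{def:T}. We consider the self-adjoint operator
$$
X_t = X + tT \quad \mbox{on $\LL$}.
$$
The second limit in the next lemma is the standard way to recover the symbol of a generalized Toeplitz operator; see \cite{Do}.

\begin{lemma} \label{lem:LP}
The strong limits
$$
W_t = \lim_{s \to +\infty} e^{\im s X_t} e^{-\im s X} \ \mbox{ on $L^2$}, \qquad
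V_t = \lim_{s \to +\infty} e^{-\im s X_t} T e^{\im s X_t} \ \mbox{ on $\LL$}
$$
exist, and $(\LL, X_t, V_t, W_t)$ is a realization with the same space $\HH$ and the same operator $T$. For $t = 0$ it is the given realization.
\end{lemma}

\begin{proof}
For $s \geq 0$, the operator $e^{-\im s X}$ preserves $L^2_-$, where $T$ vanishes. By Duhamel's formula, and then by taking orthogonal complements,
\be \label{eq:incoming}
e^{-\im s X_t} = e^{-\im s X} \mbox{ on $L^2_-$} \quad \mbox{and} \quad e^{\im s X_t} \HH \subset \HH \qquad \mbox{for $s \geq 0$}.
\ee
If the frequencies of $f \in L^2$ are bounded above, then $e^{\im s X_t} e^{-\im s X} f$ is constant for large $s$. So $W_t$ exists. It is isometric, it intertwines $e^{\im s x}$ with $e^{\im s X_t}$, and it is the identity on $L^2_-$.

Let $F, G$ belong to the dense subspace $\HH \cap \dom X$ of $\HH$. By \eqref{eq:incoming} with $t = 0$, we have $XF, XG \in \HH$. Therefore
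$$
(XF, TG) = (XF, VG) = (VF, XG) = (TF, XG).
$$
Adding $t (TF, TG)$, we get $(X_t F, TG) = (TF, X_t G)$. It follows that $(e^{\im s X_t} F, T e^{\im s X_t} G)$ is constant in $s \geq 0$.

Put $T^{(s)} = e^{-\im s X_t} T e^{\im s X_t}$, and let $P_s$ be the projection onto $e^{-\im s X_t} \HH$. We have just shown that $P_s T^{(s')} P_s = T^{(s)}$ for $s' \geq s \geq 0$. By \eqref{eq:incoming}, the kernel of $P_s$ is $e^{-\im s x} L^2_-$, so $P_s \to \one$ strongly. Hence $T^{(s)}$ has a weak limit $V_t$, and $T^{(s)} = P_s V_t P_s$ converges strongly. The limit is a self-adjoint contraction, it commutes with $e^{\im s X_t}$, and $P V_t P = T$. For $t = 0$, we have $T^{(s)} = P_s V P_s \to V$.
\end{proof}

Let $\nu(t)$ be the field of this realization. By Lemma \ref{lem:ext}, its kernel is
\be \label{eq:kernel_t}
m(t,z,w,\lambda) = \frac{k_{t,z}^* (\lambda - T)^{-1} k_{t,w}}{\kappa(z,w)} \quad \mbox{with} \quad k_{t,z} = W_t k_z .
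\ee

\begin{prop} \label{prop:exist}
The curve $\nu(t)$ is a kinetic solution with $\nu(0) = \nu_0$. Moreover, $k_{t,z} = k_z - t (X_t - \bar z)^{-1} T k_z$.
\end{prop}

\begin{proof}
{\em Step 1: The equation for $k_{t,z}$.} Let $R = (X_t - \bar z)^{-1}$, which preserves $\HH$ by \eqref{eq:incoming}. With $h = \frac{\im}{2\pi} (x - \im)^{-1}$, which has negative frequencies, we can write $k_z = h + (\bar z - \im) (x - \bar z)^{-1} h$. Hence
$$
k_{t,z} = h + (\bar z - \im) R h .
$$
Since $Th = 0$, the resolvent identity gives the stated formula for $k_{t,z}$, as well as $\pt_t k_{t,z} = -R T k_{t,z}$. From $\pt_{\bar z} k_z = (x - \bar z)^{-1} k_z$ we get $\pt_{\bar z} k_{t,z} = R k_{t,z}$.

As $R$ commutes with $V_t$ and preserves $\HH$, we have
\be \label{eq:comm}
TR - RT = P R (\one - P) V_t \quad \mbox{on $\HH$}.
\ee
For $f \in L^2_-$, the function $(f - f(\bar z)) / (x - \bar z)$ lies in $L^2_-$. Therefore $PRf = P W_t (x - \bar z)^{-1} f \in k_{t,z} \C^2$. So the operator \eqref{eq:comm} has its range in $k_{t,z} \C^2$, and there is a matrix $b(t,z)$ with
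\be \label{eq:k}
\pt_t k_{t,z} + T \, \pt_{\bar z} k_{t,z} = (TR - RT) k_{t,z} = k_{t,z} \, b(t,z)^* .
\ee
Clearly $|b| \leq 2/y$. Applying $k_{t,w}^*$ with a fixed $w$, we see that $b$ is continuous, and holomorphic in $z$.

{\em Step 2: The equation for the kernel.} We differentiate \eqref{eq:kernel_t}. Using \eqref{eq:k}, the identity $T (\lambda - T)^{-1} = \lambda (\lambda - T)^{-1} - \one$, and $(\pt_z + \pt_{\bar w}) \kappa = 0$, we obtain \eqref{eq:pol} with $b$ in place of $a$. For $z = w$, the coefficient of $\lambda^{-1}$ at infinity reads $\pt_x U^e = b + b^*$. Thus $b - \pt_z U^e$ is holomorphic and skew-Hermitian, hence constant in $z$. It tends to zero as $y \to \infty$. So $b = \pt_z U^e$, and \eqref{eq:pol} holds.

{\em Step 3: The determinant.} Formula \eqref{eq:transport} used only \eqref{eq:pol}. Together with Lemma \ref{lem:ext} (iii) for $\nu_0$, it gives
$$
(\lambda^2 - 1) \det m(t,z,z,\lambda) = \det \Psi(z,\lambda) \, \overline{\det \Psi(z,\bar\lambda)}
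$$
near $[-1,1]$. So the left side extends to an entire function of $\lambda$. It tends to $1$ at infinity and is therefore identically $1$. By Lemma \ref{lem:ext} (ii), we get $\nu(t) \in \KK$. Continuity in $t$ is clear from \eqref{eq:kernel_t}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gwp}}
Compactness is Lemma \ref{lem:top}. Parts (i) and (iv) and the group law follow from Propositions \ref{prop:unique} and \ref{prop:exist}.

To prove continuity, let $\nu_n \to \nu_0$ in $\KK$. By \eqref{eq:pol}, \eqref{eq:bound} and Cauchy's estimates, the curves $S_t \nu_n$ are equicontinuous for the metric \eqref{eq:metric}. By the Arzel\`a--Ascoli theorem, every subsequence has a locally uniformly convergent subsequence. Lemma \ref{lem:top} (i) allows us to pass to the limit in \eqref{eq:Km}. By uniqueness, the limit is $S_t \nu_0$. This proves (ii).

It remains to show (iii), which is a form of the Lax equation of \cite{GL18,GL24}. Let $a$ be the positive-frequency part of $\pt_x U$. It is bounded, it is the boundary value of $\pt_z U^e$, and
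$$
\pt_x U = a + a^*, \qquad \Dx U = -\im (a - a^*).
$$
Since $U^2 = \one$, the matrices $U$ and $a + a^*$ anticommute. So \eqref{eq:hwm} becomes $\pt_t U = -(Ua + a^* U)$. For $\lambda > 1$, the operator $C(t,h) = \lambda - T_{U(t, \cdot + h)}$ on $L^2_+$ is $C^1$ in norm. At $h = 0$ we find
$$
(\pt_t + \lambda \pt_h) C = T_U T_a + T_a^* T_U - \lambda (T_a + T_a^*) = -(C T_a + T_a^* C).
$$
Hence $(\pt_t + \lambda \pt_h) C^{-1} = T_a C^{-1} + C^{-1} T_a^*$. Because $m^e(t, z + h, \lambda) = 4\pi y \, k_z^* C(t,h)^{-1} k_z$ and $k_z^* T_a = a(z) k_z^*$, this is \eqref{eq:Km}. Continuity in $\KK$ follows from Lemma \ref{lem:top} (iv). \hfill $\Box$

\section{Homogenization and Weak Closure}

\subsection{Two-Scale Limits}
We use the notation of Theorem \ref{thm:hydro}, but we allow the oscillating datum to take values in $\GG$.

\begin{lemma} \label{lem:hom}
Let $\eta : \R \times \Omega \to \GG$ be measurable, and set $\nu^\eps_x = \eta(x, \tau_{x/\eps} \omega)$. Then $\nu^\eps$ converges in $\KK$, in probability, to a deterministic state. At rational $\lambda > 1$, the Cauchy transform of this state is
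\be \label{eq:mbar}
\bar m(x,\lambda) = \mathbb{E} \big( Q \, C(x,\cdot) \, Q \big)^{-1} \mathbb{E} \quad \mbox{with} \quad C(x,\omega) = m_{\eta(x,\omega)}(\lambda)^{-1},
\ee
where the first inverse is taken on the range of $Q$.
\end{lemma}

\begin{proof}
On $L^2(\R \times \Omega; \C^2)$, consider the unitary operator $J_\eps = e^{\im x D/\eps}$, so that $(J_\eps G)(x,\omega) = G(x, \tau_{x/\eps} \omega)$. With $D_x = -\im \pt_x$, the spectral theorem gives the strong convergence
$$
P_\eps := J_\eps^* \Pi J_\eps = \one_{D_x + D/\eps > 0} \ \to \ P_0 := \one_{D > 0} + \Pi \, \mathbb{E} .
$$
Since $C \geq \lambda - 1$, the operators $B_\eps = (P_\eps C P_\eps + \one - P_\eps)^{-1}$ converge strongly to $B_0$. Let $C^\eps(x) = C(x, \tau_{x/\eps} \omega)$. A function $f \in L^2_+$ that does not depend on $\omega$ is fixed by $J_\eps$, so $T_{C^\eps}^{-1} f = J_\eps B_\eps f$.

Next, for $g \in L^2$ and $G \in L^2(\R \times \Omega; \C^2)$, we claim that
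$$
\int_\R g^* J_\eps G \, dx \to \int_\R g^* \, \mathbb{E} G \, dx \quad \mbox{in $L^2(\Omega)$}.
$$
Both sides are bounded by $\|g\| \|G\|$, so it suffices to treat $G = \varphi(x) \psi(\omega)$ with scalar $\psi$. The left side is then $\widehat{g^* \varphi}(-D/\eps) \psi$, and the claim follows from the Riemann--Lebesgue lemma.

Consequently $(g, T_{C^\eps}^{-1} f) \to (g, \mathbb{E} B_0 f)$ in $L^2(\Omega)$. We apply \eqref{eq:schur} to $P_0 C P_0$ with the subspace $L^2_+$, and for each $x$ to $Q C(x,\cdot) Q$ with the constants. In both cases the minimum is taken over the range of $\one_{D > 0}$. So the compression of $B_0$ to $L^2_+$ is $T_{\bar m^{-1}}^{-1}$.

By \eqref{eq:kernel}, each value $m^{\eps,e}(z_j, \lambda_j)$ thus converges in probability to $\bar\Phi(z_j) \bar\Phi(z_j)^*$, where $\bar\Phi$ is the Wiener--Masani factor of $\bar m(\cdot, \lambda_j)$. Along a subsequence, all these values converge almost surely. By compactness of $\KK$, the limits are the values of some state. Taking boundary values, we see that its Cauchy transform is $\bar m$. Convergence in probability now follows from \eqref{eq:metric}.
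\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro} (i)]
For $\eta = \FF$ we have $C = \lambda - F$. So \eqref{eq:mbar} is the Cauchy transform of the measure $\bar\nu_x$ in \eqref{eq:cell}. Hence $\bar\nu \in \KK$ and $\uu_0^\eps \to \bar\nu$ in probability. It remains to note that the flow is uniformly continuous on the compact set $[-t_0, t_0] \times \KK$ for every $t_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:closure}}
Let $\GG_N$ be the set of finitely supported $\mu \in \GG$ with at most $N$ atoms in $(-1,1)$. By \eqref{eq:defect}, we have $\GG_0 = \Ss^2$.

\begin{lemma} \label{lem:finite}
The union of the sets $\GG_N$ is dense in $\GG$.
\end{lemma}

\begin{proof}
The idea is that a partial inversion makes the determinant condition linear. For a matrix $m$ with $m_{22} \neq 0$, let
$$
\widehat m = \frac{1}{m_{22}} \begin{bmatrix} \det m & m_{12} \\ m_{21} & -1 \end{bmatrix}.
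$$
If $m \xi = \zeta$, then $\widehat m (\xi_1, \zeta_2)^T = (\zeta_1, -\xi_2)^T$. Since $\Im (\bar\xi_1 \zeta_1 - \bar\zeta_2 \xi_2) = \Im (\xi^* \zeta)$, we have $\Im m \leq 0$ if and only if $\Im \widehat m \leq 0$.

Let $m = m_\mu$ with $\mu \in \GG$. The entry $m_{22}$ is the Cauchy transform of a probability measure, so it has no zeros off $[-1,1]$. Writing $\beta^\#(\lambda) = \overline{\beta(\bar\lambda)}$, we get from \eqref{def:G} that
\be \label{eq:mhat}
\widehat m = \begin{bmatrix} r & \beta \\ \beta^\# & (1 - \lambda^2) r \end{bmatrix}, \qquad r = \lambda^{-1} + O(\lambda^{-2}), \quad \beta = O(\lambda^{-1}).
\ee
By the Herglotz theorem, $\widehat m$ is an affine function plus the Cauchy transform of a nonnegative matrix measure $\Lambda$ on $[-1,1]$. Here $\Lambda_{11}$ is a probability measure, and the identity
\be \label{eq:r}
(1 - \lambda^2) r(\lambda) = \int \frac{(1 - v^2) \Lambda_{11}(dv)}{\lambda - v} - \lambda - \int v \, \Lambda_{11}(dv)
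\ee
shows that $\Lambda_{22} = (1 - v^2) \Lambda_{11}$. Positivity of $\Lambda$ means that $\Lambda_{12} = h(v) \Lambda_{11}$ with $v^2 + |h|^2 \leq 1$. Thus there is a probability measure $\sigma$ on the ball $\{ (v,h) \in \R \times \C : v^2 + |h|^2 \leq 1 \}$ with
\be \label{eq:sigma}
r(\lambda) = \int \frac{d\sigma}{\lambda - v}, \qquad \beta(\lambda) = \int \frac{h \, d\sigma}{\lambda - v}.
\ee

Conversely, let $\sigma$ be any probability measure on this ball. Then \eqref{eq:sigma} and \eqref{eq:mhat} define a function with $\Im \widehat m \leq 0$ on $\C_+$, by \eqref{eq:r}. It is the partial inverse of
$$
m = \begin{bmatrix} r + \beta \beta^\# q & \beta q \\ \beta^\# q & q \end{bmatrix} \quad \mbox{with} \quad q = \frac{1}{(\lambda^2 - 1) r}.
$$
This function satisfies the conditions of the Herglotz theorem, and $\det m = rq = (\lambda^2 - 1)^{-1}$. So it is the Cauchy transform of some $\mu \in \GG$. The map $\sigma \mapsto \mu$ is continuous and onto $\GG$. Finitely supported measures $\sigma$ are dense, and for them $m$ is rational, so that $\mu$ has finite support.
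\end{proof}

\begin{lemma}[Removing an Atom] \label{lem:darboux}
Let $N \geq 1$ and $\mu \in \GG_N$. There is a continuous loop $\eta : \R / 2\pi\Z \to \GG_{N-1}$ for which \eqref{eq:mbar} equals $m_\mu$.
\end{lemma}

\begin{proof}
If $\mu \in \GG_{N-1}$, we take the constant loop. Otherwise, let $v_* \in (-1,1)$ be an atom, and write $m = m_\mu$. Since $\det m$ has no double pole at $v_*$, the matrix $\mu(\{v_*\})$ has rank one. After conjugation by a constant unitary matrix, it equals $\diag(\gamma, 0)$ with $\gamma > 0$. Since $\det m$ has no simple pole there either, $m_{22}(v_*) = 0$. Moreover,
$$
\delta := -m_{22}'(v_*) = \int \frac{\mu_{22}(dv)}{(v_* - v)^2} > 0 .
$$
For $\zeta \in \C$, we apply the Darboux-type transformation
$$
m_\zeta(\lambda) = G_\zeta(\lambda) \, m(\lambda) \, G_\zeta(\bar\lambda)^*, \qquad G_\zeta(\lambda) = \begin{bmatrix} 1 & \zeta / (\lambda - v_*) \\ 0 & 1 \end{bmatrix}.
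$$
Only the upper left entry of $m_\zeta$ can be singular at $v_*$. It has at most a simple pole, with residue
$$
\gamma + 2 \Re \big( \zeta \, m_{21}(v_*) \big) - \delta |\zeta|^2 .
$$
This residue vanishes on a circle that encloses $\zeta = 0$. For $\zeta$ on the circle, $m_\zeta$ is rational and has poles only at the other atoms $v$ of $\mu$. These poles are simple, with residues $G_\zeta(v) \mu(\{v\}) G_\zeta(v)^* \geq 0$. Also $\lambda m_\zeta \to \one$ at infinity, and $\det m_\zeta = \det m$. So $m_\zeta$ is the Cauchy transform of an element of $\GG_{N-1}$.

Let $\phi$ be a M\"obius map from the unit disk onto the interior of the circle, with $\phi(0) = 0$. Let $\eta(\theta)$ be the measure belonging to $\zeta = \phi(e^{\im \theta})$. For $\lambda > 1$, the function $\Phi = G_{\phi(\cdot)}(\lambda) m(\lambda)^{1/2}$ and its inverse are bounded and holomorphic in the disk, and $m_\eta = \Phi \Phi^*$ on the boundary. Hence $(QCQ)^{-1} = \Phi Q \Phi^*$ on the range of $Q$. Its compression to the constants is $\Phi(0) \Phi(0)^* = m(\lambda)$.
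\end{proof}

We can now prove Theorem \ref{thm:closure}. Let $\KK'$ be the closure in $\KK$ of the rational maps. By the theorems of Lusin and Weierstrass, every measurable map $\R \to \Ss^2$ is an a.\,e.~limit of inverse stereographic projections of complex polynomials. So $\KK'$ contains all $\GG_0$-valued states, by Lemma \ref{lem:top} (iii).

Suppose that $\KK'$ contains all $\GG_{N-1}$-valued states. Let $\nu$ take finitely many values in $\GG_N$. Lemma \ref{lem:darboux} provides a loop for each value, and hence a measurable map $\eta(x,\theta) \in \GG_{N-1}$. The states $\eta(x, \theta + x/\eps)$ lie in $\KK'$, and by Lemma \ref{lem:hom} they converge to $\nu$ in probability with respect to $\theta$. Thus $\nu \in \KK'$. By a.\,e.~approximation, $\KK'$ contains all $\GG_N$-valued states. This completes the induction.

By Lemma \ref{lem:finite}, every state is an a.\,e.~limit of states with finitely many values in $\bigcup_N \GG_N$. Hence $\KK' = \KK$. Statements (i) and (ii) now follow from Theorem \ref{thm:gwp}. \hfill $\Box$

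\subsection{Diagonal Solutions and Proof of Corollary \ref{cor:plane}}

\begin{lemma} \label{lem:diag}
Let $\chi : \R \times [-1,1] \to [0,1]$ be measurable. Then
$$
m = \diag \Big( \frac{e^{\psi}}{\lambda + 1}, \frac{e^{-\psi}}{\lambda - 1} \Big) \quad \mbox{with} \quad \psi(t,x,\lambda) = \int_{-1}^1 \frac{\chi(x - tv, v)}{\lambda - v} \, dv
$$
defines a kinetic solution. Its first moment is $\uu = (0, 0, u_3)$ with $u_3 = -1 + \int_{-1}^1 \chi(x - tv, v) \, dv$.
\end{lemma}

\begin{proof}
For $\Im \lambda > 0$, we have $\arg(\lambda + 1) - \arg(\lambda - 1) \leq \Im \psi \leq 0$. So both diagonal entries have their argument in $(-\pi, 0)$, and $m$ is the Cauchy transform of a state. Expansion at infinity gives the first moment. By the formula for scalar outer functions, $m^e$ is obtained by replacing $\psi$ with its harmonic extension $\psi^e$. In particular the curve is continuous in $\KK$. Finally, $(\pt_t + \lambda \pt_x) \psi^e = \pt_x u_3^e$, which is \eqref{eq:Km}.
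\end{proof}

\begin{remark*}
Take $\chi = \frac12 + \varphi(x) p_N(v)$, where $p_N$ is the Legendre polynomial of degree $N \geq 1$ and $\varphi \in C_c^\infty(\R)$ is small and nonzero. At $t = 0$, the moments of order at most $N$ are those of the stationary solution with $\chi = \frac12$, for which $\uu \equiv 0$. However, $\pt_t^N u_3(0,\cdot)$ is a nonzero multiple of $\varphi^{(N)}$.
\end{remark*}

To prove Corollary \ref{cor:plane}, we replace $x/\eps$ by $x/\eps + \omega$ with $\omega \in \R / 2\pi\Z$ and apply Theorem \ref{thm:hydro} (i). The constant $(1,0)^T$ is an eigenvector of $\mathsf{T}_x$ with eigenvalue $v_0(x)$. So $\bar m$ is diagonal with $\bar m_{11} = (\lambda - v_0)^{-1}$, and the determinant fixes $\bar m_{22}$. This is the datum in Lemma \ref{lem:diag} with $\chi = \one_{\{ v < v_0(x) \}}$. Changing $\omega$ conjugates the datum by a constant diagonal unitary matrix, which leaves the distance \eqref{eq:metric} to $\bar\nu$ unchanged. Thus the data converge to $\bar\nu$ for $\omega = 0$ as well, and Theorem \ref{thm:gwp} (ii) concludes the proof. \hfill $\Box$

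\section{Spectral Analysis of the Defect}

\subsection{Proof of Theorem \ref{thm:rough}}
Part (i) follows from Theorem \ref{thm:gwp} and Lemma \ref{lem:top}, by expanding the square.

For (ii), we use the realization with $\LL = L^2$, $\HH = L^2_+$ and $T = T_{U_0}$. Let $\mathcal{N}$ be the orthogonal complement of all vectors $g(V_t) W_t f$, where $g \in C([-1,1])$ and $f \in L^2$. This space reduces $X_t$ and $V_t$, and it lies in $L^2_+$. On $\mathcal{N}$ we thus have $T = P V_t P = V_t$, so $\mathcal{N}$ reduces $X = X_t - tT$. A subspace of $L^2_+$ that is invariant under all $e^{\im s x}$ is trivial. Hence $\mathcal{N} = \{0\}$, and the isometry $g(V_t) W_t f \mapsto g(v) f(x)$ extends to a unitary equivalence
\be \label{eq:model}
(L^2, X_t, V_t) \ \simeq \ \Big( \int^\oplus_\R L^2(\nu_{t,x}) \, dx, \ x, \ v \Big).
\ee
So $X_t$ is absolutely continuous, with multiplicity $N_t(x) = \dim L^2(\nu_{t,x}) \geq 2$. A pure measure has dimension two. Conversely, if the dimension is two, then multiplication by $v$ equals $U$, so that $\int v^2 d\nu_{t,x} = U^2$. Then \eqref{eq:defect} reads $1 - |\uu|^2 = 2 - 2|\uu|^2$, which gives $|\uu| = 1$.

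For (iii), note that the nonnegative function
$$
\Delta(t, \uu_0) = \int_\R \frac{1 - |\uu(t,x)|^2}{1 + x^2} \, dx
$$
is upper semicontinuous, because $\uu(t)$ depends weakly continuously on $(t, \uu_0)$. Therefore
$$
\WW = \bigcap_{n \geq 1} \big\{ \uu_0 : \Delta(t, \uu_0) < 1/n \mbox{ for all } |t| \leq n \big\}
$$
is a $G_\delta$-set. It is dense since it contains the rational maps, and invariant by the group law. Continuity in $L^2_\loc$ follows from Lemma \ref{lem:top} (iv). By (i), a trajectory in $\WW$ is at every time an $L^2_\loc$-limit of rational solutions. So we can pass to the limit in the time-integrated form of \eqref{eq:weak}. \hfill $\Box$

\subsection{Free Transport of the Support}

\begin{lemma} \label{lem:prop}
Let $\nu_0 \in \KK$ with any realization, and let $t \in \R$. For a.\,e.~$x$ and every $v \in \supp \nu_{t,x}$, there are $G_n \in \HH \cap \dom X$ with $\|G_n\| \to 1$ and
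$$
(T - v) G_n \to 0, \qquad \big( X - (x - tv) \big) G_n \to 0 .
$$
\end{lemma}

\begin{proof}
Take $x$ such that $\nu^e_{t, x + \im y} \to \nu_{t,x}$, and let $\delta > 0$. Choose a continuous function $g$ supported in $(v - \delta, v + \delta)$ and a unit vector $\xi \in \C^2$ with $\xi^* (\int |g|^2 d\nu_{t,x}) \xi > 0$. Set $e_y = \sqrt{4\pi y} \, W_t k_{x + \im y} \xi \in \HH$ and $R = (X_t + \im)^{-1}$. As $y \to 0$, the unit vectors $e_y$ tend weakly to zero, $(R - (x + \im)^{-1}) e_y \to 0$, and $\|g(T) e_y\|$ has a positive limit.

The commutator \eqref{eq:comm} has finite rank, so $[g(T), R]$ is compact on $\HH$. For small $y$, the unit vector $F = g(T) e_y / \|g(T) e_y\|$ therefore satisfies
$$
\|(T - v) F\| \leq \delta, \qquad \|(R - (x + \im)^{-1}) F\| \leq \delta .
$$
Let $F_n$ be such a vector for $\delta = 1/n$, and put $G_n = (x + \im) R F_n$. Then $G_n - F_n \to 0$ and $(X_t - x) G_n = (x + \im)(F_n - G_n) \to 0$. The claim follows from $X = X_t - tT$.
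\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro} (ii)]
Let $\mathfrak{h} = Q L^2(\Omega; \C^2)$ be the Hardy space of the circle. We realize $\bar\nu$ on $\LL = L^2(\R; \mathfrak{h})$, with $V$ acting as $\mathsf{T}_x$. Let $G_n$ be as in Lemma \ref{lem:prop}, and put $x_0 = x - tv$. The $G_n$ concentrate at $x_0$, and $\mathsf{T}_x$ is norm continuous in $x$. Hence $(P \mathsf{T}_{x_0} P - v) G_n \to 0$.

After Fourier transformation in $x$, we have $\HH = L^2(\R_+; \mathfrak{h}) \oplus L^2(\R_-; e^{\im \theta} \mathfrak{h})$. On the first summand, $P \mathsf{T}_{x_0} P$ acts as $\mathsf{T}_{x_0}$. On the second, it acts as the compression of $\mathsf{T}_{x_0}$ to $e^{\im \theta} \mathfrak{h}$, which is unitarily equivalent to $\mathsf{T}_{x_0}$. Thus $v \in \sigma(\mathsf{T}_{x_0})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:jump}}
We work with $\LL = L^2$ and $T = T_{U_0}$.

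\subsubsection*{Step 1: There is no defect outside the fans}
Let $x$ be as in Lemma \ref{lem:prop}, with $|\uu(t,x)| < 1$. By \eqref{eq:defect}, there is $v \in \supp \nu_{t,x}$ with $|v| < 1$. Put $x_0 = x - tv$, and let $A$ be the step function formed by the one-sided limits of $U_0$ at $x_0$. The vectors $G_n \in L^2_+$ concentrate at $x_0$, so $(U_0 - A) G_n \to 0$. Hence $v$ lies in the spectrum of $T_A$ on $L^2_+$. If $x_0$ were a point of continuity, this spectrum would be $\{\pm 1\}$. So $x_0 = x_j$ for some $j$, and $|v| \geq c_j$ by Lemma \ref{lem:step}. Thus $x$ lies in the $j$-th fan.

\subsubsection*{Step 2: Scattering states at a jump}
By translation, we may assume that $x_j = 0$. We drop the index $j$ and take $\alpha \leq 1$. Let $A$ be the step function at $0$, and set $\varrho(x) = \min \{ |x|, 1 \}^\alpha$. Then $|U_0 - A| \lesssim \varrho$. With $R = (X_t + \im)^{-1}$, consider the bounded operator
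$$
Z = \one - R (t T_A + \im) = (\one - tRT) \frac{x}{x + \im} + t R (T - T_A).
$$
It satisfies $\|ZF\| \lesssim \|\varrho F\|$ for $F \in L^2_+$.

Let $f$ be a wave packet as in Lemma \ref{lem:step} (ii), and write $f_s = e^{\im s t T_A} f$. The function $\tilde f = (t T_A + \im) f$ is again such a wave packet. So $\|\varrho f_s\| + \|\varrho \tilde f_s\| = O(s^{-2})$ as $s \to +\infty$. We have
$$
\frac{d}{ds} \big( e^{-\im s X_t} R \tilde f_s \big) = -\im \, e^{-\im s X_t} Z \tilde f_s, \qquad R \tilde f_s = f_s - Z f_s .
$$
Hence the limit $G = \lim_{s \to +\infty} e^{-\im s X_t} f_s$ exists. By Lemma \ref{lem:LP} and $(T - T_A) f_s \to 0$, we get
$$
e^{\im \tau X_t} G = \lim_{s \to +\infty} e^{-\im s X_t} f_{s + \tau}, \qquad
e^{\im \tau X_t} V_t G = \lim_{s \to +\infty} e^{-\im s X_t} T_A f_{s + \tau}
$$
for all $\tau \in \R$. Consequently,
\be \label{eq:cook}
\big( G, e^{\im \tau X_t} (\one - V_t^2) G \big) = \big( f, e^{\im \tau t T_A} (\one - T_A^2) f \big).
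\ee

\subsubsection*{Step 3: The fans are filled}
Both sides of \eqref{eq:cook} are Fourier transforms of finite positive measures on $\R$, so these measures agree. By \eqref{eq:model} and \eqref{eq:defect}, the left one vanishes on $E = \{ x : |\uu(t,x)| = 1 \}$. In the notation of Lemma \ref{lem:step}, the right one is the image of $(1 - \ell(\xi)^2) |\varphi(\xi)|^2 d\xi$ under the map $\xi \mapsto \pm t \ell(\xi)$.

For each sign, this map is a diffeomorphism from the half-line $I_\pm$ onto the open interval between $\pm ct$ and $\pm t$. We can choose $\varphi$ without zeros on any given compact subinterval of $I_\pm$. Hence $E$ meets both intervals in a null set. This completes the proof of Theorem \ref{thm:jump}. \hfill $\Box$

\begin{appendix}
\section{Toeplitz Operators with a Step Symbol}

Let $\uu^+ \neq \uu^-$ be unit vectors, and let $A(x)$ be the matrix of $\uu^\pm$ for $\pm x > 0$. We set
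$$
c = \tfrac12 |\uu^+ + \uu^-|, \qquad \ell(\xi) = \big( c^2 + (1 - c^2) \tanh^2 (\pi \xi) \big)^{1/2}.
$$
Part (i) below is the classical diagonalization by the Mellin transform; see \cite{BS} for background.

\begin{lemma} \label{lem:step}
The following holds.
\begin{itemize}
\item[(i)] The formula
\be \label{eq:mellin}
f(x) = \frac{1}{\sqrt{2\pi}} \int_\R \frac{(x + \im 0)^{-\frac12 + \im \xi}}{\sqrt{1 + e^{-2\pi \xi}}} \, \varphi(\xi) \, d\xi
\ee
defines a unitary map $\varphi \mapsto f$ from $L^2(\R; \C^2)$ onto $L^2_+$. It transforms $T_A$ into multiplication by a smooth Hermitian matrix $M(\xi)$ with eigenvalues $\pm \ell(\xi)$. In particular, the spectrum of $T_A$ on $L^2_+$ is $\{ c \leq |v| \leq 1 \}$.
\item[(ii)] Fix $t \neq 0$ and a sign, and let $I_\pm = \{ \xi : \pm t \xi > 0 \}$. Suppose that $f$ is a wave packet, by which we mean that $\varphi \in C_c^\infty(I_\pm; \C^2)$ and $M \varphi = \pm \ell \varphi$. Then, for every $\alpha > 0$,
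$$
\big\| \min \{ |x|, 1 \}^\alpha \, e^{\im s t T_A} f \big\|_{L^2} = O(s^{-2}) \quad \mbox{as $s \to +\infty$}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
The map $f \mapsto e^{\zeta/2} f(e^\zeta)$ identifies $L^2_+$ with the Hardy space of the strip $0 < \Im \zeta < \pi$, and \eqref{eq:mellin} is the Paley--Wiener representation of that space. For $x < 0$, we have $(x + \im 0)^{-1/2 + \im \xi} = -\im e^{-\pi \xi} |x|^{-1/2 + \im \xi}$. Plancherel's theorem in the variable $\log |x|$ gives, for every constant matrix $N$,
$$
\int_{\pm x > 0} f^* N f \, dx = \int_\R \frac{1 \pm \tanh (\pi \xi)}{2} \, \varphi^* N \varphi \, d\xi .
$$
So $M(\xi)$ is the matrix of the vector $\frac12 (\uu^+ + \uu^-) + \frac12 \tanh(\pi \xi) (\uu^+ - \uu^-)$. The two summands are orthogonal, and thus this vector has length $\ell(\xi)$. This proves (i). Since $\ell > 0$ on $I_\pm$, the eigenvectors can be chosen smooth there.

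In (ii), we have $\pm t \ell' \geq 2\delta$ on $\supp \varphi$ for some $\delta > 0$. On each half-line, $e^{\im s t T_A} f$ equals $|x|^{-1/2}$ times an oscillatory integral with a fixed amplitude in $C_c^\infty$ and with phase $\xi \log |x| \pm s t \ell(\xi)$. For $|x| \geq e^{-\delta s}$, the derivative of the phase is at least $\log |x| + 2\delta s \geq \delta s$, while its higher derivatives are $O(s)$. Three integrations by parts give
$$
|e^{\im s t T_A} f(x)| \lesssim |x|^{-1/2} (\log |x| + 2\delta s)^{-3} \quad \mbox{for $|x| \geq e^{-\delta s}$}.
$$
This region contributes $O(s^{-5/2})$ to the norm, and the remaining region contributes $O(e^{-\alpha \delta s})$.
\end{proof}
\end{appendix}

\end{document}
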